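\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divg}{div}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\tg}{\widetilde{\mathbf{g}}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

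\title{Global Weighted Poincar\'e Metrics on Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Dirichlet problem at infinity for weighted Poincar\'e metrics on compact three-manifolds when $(m-1)\mu<0$. For arbitrary boundary data, a solution exists if and only if the manifold is hyperbolizable, and it is unique.
\end{abstract}

\maketitle

\section{Introduction}

A Poincar\'e metric is an asymptotically hyperbolic Einstein metric with a prescribed conformal infinity. Fefferman and Graham~\cite{FG} constructed such metrics as formal power series. The \emph{Dirichlet problem at infinity} asks for a complete solution on a given compact manifold $X$ with boundary, and whether it is unique. In dimension three the solutions are hyperbolic, and the problem is settled by theorems of Thurston~\cite{Thurston}, Ahlfors--Bers~\cite{AB} and Marden~\cite{Marden}.

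In higher dimensions the Einstein equation has local degrees of freedom, and much less is known. Nondegenerate solutions can be perturbed~\cite{GL,Biquard,Lee06}, but some conformal classes have no filling on the ball~\cite{GH}. Results for large data generally assume positivity. This is so for the degree theory of Anderson~\cite{Anderson}, and for the equivariant fillings of Yamabe-positive classes on $S^3$ found recently by Loren~\cite{Loren} and by Mazurowski, Wang, Yao and Zhou~\cite{MWYZ}.

Case and Khaitan~\cite{CK} extended the formal theory to \emph{smooth metric measure spaces} $(M^d,g,f,m,\mu)$. Here $f$ is a positive function, $m\geq0$ is a real dimensional parameter, and $\mu\in\mathbb R$ is a curvature parameter. The conformal class $[g,f]$ consists of the pairs $(\omega^2g,\omega f)$ with $\omega>0$. A \emph{weighted Poincar\'e space} is a conformally compact pair $(g_+,f_+)$ which formally solves
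\begin{equation}\label{eq:main}
\begin{gathered}
\Ric(g_+)-\frac m{f_+}\nabla^2f_+=-(d+m)g_+,\\
f_+\Delta f_++(m-1)\bigl(|\nabla f_+|^2-\mu\bigr)=(d+m)f_+^2 .
\end{gathered}
\end{equation}
We call it \emph{exact} if it solves~\eqref{eq:main} on the whole interior of $X$. Exact solutions are quasi-Einstein manifolds. For $m=1$ they are static vacuum spaces, and Anderson, Chru\'sciel and Delay~\cite{ACD} constructed them for boundary data of nonnegative curvature on $S^2$. Their analogues for $m=\infty$ are expanding Ricci solitons, which Deruelle~\cite{Deruelle} and Bamler--Chen~\cite{BC} constructed from cones satisfying positivity conditions.

When $m>0$, the system~\eqref{eq:main} has local degrees of freedom already for $d=2$. We show that its Dirichlet problem nevertheless has the same answer as for hyperbolic metrics. We assume no smallness, symmetry or curvature condition on the boundary data. Call a compact orientable three-manifold with nonempty boundary \emph{hyperbolizable} if it is irreducible and its fundamental group does not contain $\mathbb Z^2$.

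\begin{Theorem}\label{thm:main}
Let $X$ be a compact, connected, orientable three-manifold with nonempty boundary $M$. Let $(M^2,[g,f],m,\mu)$ be a conformal class of smooth metric measure spaces with $0<m<\infty$ and $(m-1)\mu<0$. Then
\begin{enumerate}[label=$(\roman*)$]
\item there is an exact weighted Poincar\'e space on $X$ with conformal infinity $(M,[g,f],m,\mu)$ if and only if $X$ is hyperbolizable;
\item it is unique up to diffeomorphisms which are the identity on $M$; and
\item the metric $f_+^{2m}g_+$ is complete and has negative sectional curvature.
\end{enumerate}
\end{Theorem}

The asymptotic conditions are made precise in Definition~\ref{def:poincare}. For $m>1$ the sign condition is sharp: if $\mu\geq0$, then $M$ must be connected (Proposition~\ref{prop:sharp}), which excludes many hyperbolizable manifolds.

The key to Theorem~\ref{thm:main} is that every solution is nondegenerate, although $g_+$ is subject to no curvature hypothesis.

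\begin{Theorem}\label{thm:stable}
The weighted Einstein operator~\eqref{eq:L} of any exact weighted Poincar\'e space with $d=2$, $0<m<\infty$ and $(m-1)\mu<0$ has strictly positive $L^2$-spectrum.
\end{Theorem}

Taking warped products gives large-data existence in higher dimensions, including for the unweighted problem.

\begin{Corollary}\label{cor:high}
Let $X$ be as in Theorem~\ref{thm:main} and hyperbolizable. Let $(N^k,g_N)$, $k\geq2$, be a closed manifold with $\Ric(g_N)=\nu g_N$, $\nu<0$. For every metric $g$ and positive function $f$ on $M$,
\begin{enumerate}[label=$(\roman*)$]
\item $[g+f^2g_N]$ is the conformal infinity of a Poincar\'e--Einstein metric on $X\times N$; and
\item if $m>0$ and $(m-1)\mu=\nu$, then $(M\times N,[g+f^2g_N,f],m,\mu)$ is the conformal infinity of an exact weighted Poincar\'e space on $X\times N$.
\end{enumerate}
\end{Corollary}

Every closed orientable surface bounds a hyperbolizable manifold, namely a handlebody. By~\cite[Section~5]{CK}, the Lorentzian cone over each exact solution solves the weighted ambient equations on the whole interior of the null cone. We do not address general boundary data for $d\geq3$.

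Our proof uses the dimensional parameter as a continuity parameter, and deforms each solution to a hyperbolic metric as $m\to0$. Theorem~\ref{thm:stable} gives openness. It comes from a sum-of-squares identity which combines the Bochner formula of Koiso~\cite{Koiso} with a weight in the spirit of the Anderson--Chow estimate~\cite{AC}. The same identity, fed into a Gronwall argument, controls the solutions near infinity. Negative curvature then rules out collapse. The plan of controlling a deformation in $L^2$ and treating Margulis tubes separately is modeled on Hodgson--Kerckhoff~\cite{HK}. Our gradient estimates are related to those of Lee~\cite{Lee95} and Case~\cite{Case}, and the gauge is the weighted form of that of Graham--Lee~\cite{GL}.

Section~\ref{sec:smms} fixes notation. Section~\ref{sec:poincare} defines our class of solutions and computes their curvature. Theorem~\ref{thm:stable} is proved in Section~\ref{sec:linear}. Section~\ref{sec:local} treats boundary expansions and local uniqueness. Theorem~\ref{thm:main} and Corollary~\ref{cor:high} are proved in Section~\ref{sec:global}. Section~\ref{sec:sharp} shows that the sign condition is needed.

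\section{Smooth metric measure spaces}\label{sec:smms}

From now on $d=2$, and we drop the subscript on $g_+$. Set
\[
n:=m+2,\qquad \nu:=(m-1)\mu,\qquad u:=\log f_+ .
\]
We regard $m\geq0$ and $\nu$ as independent parameters. A \emph{structure} on a three-manifold is a pair $\bg=(g,2u)$ of a metric and a function. Its variations are written $\bh=(h,\psi)$. We put
\[
q:=-\nu e^{-2u},\qquad s:=\Delta u,\qquad \Delta_\phi:=\Delta+m\nabla_{\nabla u},\qquad dv_\phi:=e^{mu}\dvol_g .
\]
Equation~\eqref{eq:main} says that
\begin{equation}\label{eq:E}
\mE(\bg):=\bigl(\Ric-m(\nabla^2u+du\otimes du)+ng,\ \ n-q-\Delta_\phi u\bigr)
\end{equation}
vanishes. For a pair $\bh$ and a vector field $Y$, define
\begin{gather*}
\tr\bh:=\tr h+m\psi,\qquad \delta^*Y:=\bigl(\tfrac12\mathcal L_Yg,\ Yu\bigr),\\
\beta\bh:=\divg h+m\,h(\nabla u)-m\psi\,du-\tfrac12d\tr\bh .
\end{gather*}
Every structure satisfies the weighted Bianchi identity $\beta\mE(\bg)=0$. Set
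\[
L:=2D\mE_\bg-2\delta^*\beta,\qquad P:=-2\beta\delta^* .
\]
We call $L$ the \emph{weighted Einstein operator}. If $\mE(\bg)=0$, direct computation gives
\begin{equation}\label{eq:L}
\begin{split}
L\bh=\Bigl(&-\Delta_\phi h-2\Rm(h)+m\bigl(du\otimes h(\nabla u)+h(\nabla u)\otimes du\bigr)+2m\psi\nabla^2u,\\
&-\Delta_\phi\psi+2\lp\nabla^2u,h\rp+2(n-s)\psi\Bigr),
\end{split}
\end{equation}
where the curvature action is normalized by $\Rm(g)=\Ric$, and
\begin{equation}\label{eq:P}
PY=-\Delta_\phi Y+nY+m(Yu)\nabla u,\qquad \beta L=P\beta,\qquad \tr L=(-\Delta_\phi+2n)\tr .
\end{equation}
For integers $m\geq2$, these are the usual formulas for the Einstein metric $g+e^{2u}g_N$, where $\Ric(g_N)=\nu g_N$, applied to the tensor $h+\psi e^{2u}g_N$. For $m>0$, the operator $L$ is symmetric with respect to
\[
\|\bh\|_m^2:=\int\bigl(|h|^2+m\psi^2\bigr)dv_\phi .
\]

\begin{Lemma}\label{lem:bochner}
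If $\mE(\bg)=0$, then $s+q+m|\nabla u|^2=n$ and
\begin{align}
\Delta_\phi|\nabla u|^2&=2|\nabla^2u|^2+2(q-s)|\nabla u|^2,\label{eq:bochner}\\
\Delta_\phi s&=2\bigl(q+m|\nabla u|^2\bigr)s-4q|\nabla u|^2-2m|\nabla^2u|^2 .\label{eq:s}
\end{align}
The metric $g^*:=e^{2mu}g$ satisfies
\begin{equation}\label{eq:ricstar}
\Ric(g^*)=m(m+1)\,du\otimes du-\bigl(n+m(n-q)\bigr)g,
\end{equation}
and its sectional curvature on a plane with $g$-unit normal $e$ is
\begin{equation}\label{eq:sec}
-e^{-2mu}\Bigl(\tfrac12\bigl((m+1)s+q\bigr)+m(m+1)(eu)^2\Bigr).
\end{equation}
\end{Lemma}

\begin{proof}
The first claim is the second component of~\eqref{eq:E}. Equation~\eqref{eq:bochner} is the weighted Bochner formula, using $\Ric-m\nabla^2u=m\,du\otimes du-ng$ and $\nabla q=-2q\nabla u$. Together with $\Delta_\phi q=q\bigl(4|\nabla u|^2-2(n-q)\bigr)$, it gives~\eqref{eq:s}. Equation~\eqref{eq:ricstar} is the conformal transformation law. Equation~\eqref{eq:sec} follows because, in dimension three, the curvature of a plane is half the scalar curvature minus the Ricci curvature of its unit normal.
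\end{proof}

\section{Weighted Poincar\'e spaces}\label{sec:poincare}

Fix $X$ and $M$ as in Theorem~\ref{thm:main}, and write $X^\circ$ for the interior of $X$. Let $(\gamma,1)$ be the representative of $[g,f]$ with density $1$, and let $K$ be the Gauss curvature of $\gamma$. Fix a collar $M\times[0,1)$, and extend its second coordinate to a defining function $r$. Let $\bg_0=(g_0,2u_0)$, where $u_0=-\log r$ and $g_0=r^{-2}(dr^2+\gamma)$ near $M$. We write $C^{j}_\delta$ and $C^{j,\alpha}_\delta$ for $r^\delta$ times the $C^j$ and H\"older spaces of $g_0$, with $\alpha\in(0,1)$ fixed.

\begin{Definition}\label{def:poincare}
A \emph{Poincar\'e structure} with parameter $(m,\nu)$ is a solution of $\mE(\bg)=0$ on $X^\circ$ such that $\bg-\bg_0\in C^6_\delta$ for some $\delta>0$. When $m>0$ and $\nu=(m-1)\mu$, we call $(X^\circ,g,e^u,m,\mu)$ an \emph{exact weighted Poincar\'e space} with conformal infinity $(M,[\gamma,1],m,\mu)$.

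Two Poincar\'e structures are \emph{equivalent} if one is the pullback of the other by a diffeomorphism of $X^\circ$ which extends continuously to the identity of $M$.
\end{Definition}

\begin{Lemma}\label{lem:closed}
An equivalence between structures in $\bg_0+C^6_\delta$, $\delta\leq1$, moves points by $g_0$-distance $O(r^\delta)$. If $\bg_j\to\bg$ and $\bg_j'\to\bg'$ in $\bg_0+C^6_\delta$, and $\bg_j$ is equivalent to $\bg_j'$ for all $j$, then $\bg$ is equivalent to $\bg'$.
\end{Lemma}

\begin{proof}
Near $M$, the field $\nabla u/|\nabla u|^2$ differs from $-r\partial_r$ by $O(r^\delta)$. Its flow line through $x$ therefore converges to a point $\pi(x)\in M$, within $\gamma$-distance $O(r^{1+\delta})$ of the projection of $x$. An equivalence preserves $u$ and $\pi$, which proves the first claim. The constants are uniform for convergent sequences, so the second claim follows from the Arzel\`a--Ascoli theorem.
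\end{proof}

Until Section~\ref{sec:sharp} we assume that $\nu<0$, so that $q>0$.

\begin{Proposition}\label{prop:negative}
Every Poincar\'e structure satisfies $s>0$. Hence $q<n$, $m|\nabla u|^2<n$ and $u>\frac12\log(-\nu/n)$. The metric $g^*$ is complete and negatively curved, and $X$ is hyperbolizable.
\end{Proposition}

\begin{proof}
At infinity $s\to2$. By~\eqref{eq:s}, $\Delta_\phi s\leq cs$ for a function $c\geq0$, so the strong maximum principle gives $s>0$. The three inequalities follow from Lemma~\ref{lem:bochner}. In particular $g^*$ is complete, and it is negatively curved by~\eqref{eq:sec}.

By the Cartan--Hadamard theorem, $X^\circ$ is covered by $\mathbb R^3$, so $X$ is irreducible. For small $r_0$, the compact domain $\{r\geq r_0\}$ has convex boundary in $g^*$. Thus every nontrivial element of $\pi_1(X)$ has an axis, and Preissmann's argument shows that abelian subgroups are cyclic.
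\end{proof}

\begin{Definition}
Let $A\geq1$. A Poincar\'e structure is \emph{$A$-controlled} if $m\leq A$, $|\nabla u|\leq A$, and $s\geq1$ wherever $q\leq1/A$.
\end{Definition}

Each Poincar\'e structure is $A$-controlled for some $A$.

\begin{Lemma}\label{lem:bounded}
On an $A$-controlled structure, $\Rm$, $du$, $q$ and their covariant derivatives of order $j$ are bounded in terms of $A$ and $j$.
\end{Lemma}

\begin{proof}
On the unit ball about a point $x$, rescale $g^*$ by the constant $e^{-2mu(x)}$. The result is uniformly equivalent to $g$. It has bounded curvature by~\eqref{eq:sec}, and the Laplacian of $u$ in this metric is $e^{-2m(u-u(x))}(n-q)$. Pull back to a ball of definite size in $T_xX$ and pass to harmonic coordinates. There this equation and~\eqref{eq:ricstar} form an elliptic system, which we bootstrap.
\end{proof}

\section{Linear theory}\label{sec:linear}

\subsection{An identity for the weighted Einstein operator}

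Let $\bg$ be a Poincar\'e structure with $m>0$. In this subsection we write
\[
\eps:=1/m,\qquad v:=m\nabla u,\qquad H:=m\nabla^2u,\qquad S:=ms=\tr H .
\]
For a symmetric two-tensor $h$, set $\tau:=\tr h$ and
\[
C_{ijk}:=\nabla_ih_{jk}-\nabla_jh_{ik},\qquad D_{ijk}:=C_{ijk}+v_ih_{jk}-v_jh_{ik}.
\]
Let $D^0$ be the totally trace-free part of $D$.

\begin{Proposition}\label{prop:identity}
If $\bh\in H^2(dv_\phi)$ satisfies $\tr\bh=0$ and $\beta\bh=0$, then
\begin{equation}\label{eq:identity}
\begin{split}
\lp L\bh,\bh\rp_m=\int\Bigl[\,&\frac12|D^0|^2+\frac{1+3\eps}4|\nabla\tau+2h(v)|^2+\frac{1+\eps}4S^2\Bigl|\nabla\frac\tau S\Bigr|^2+\frac{1+\eps}2S\Bigl|h-\frac\tau SH\Bigr|^2\\
&+\eps(1+\eps)\frac{q|v|^2}S\tau^2+\frac q2\bigl(|h|^2+3\eps\tau^2\bigr)\Bigr]dv_\phi .
\end{split}
\end{equation}
\end{Proposition}

\begin{proof}
Put $w:=h(v)$, $z:=\nabla\tau$ and $y:=\tau v$. Write $\doteq$ for equality after integration against $dv_\phi$. All integrations by parts are justified by completeness, Lemma~\ref{lem:bounded} and $\inf S>0$. The equations and hypotheses read
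\begin{gather*}
\Ric=H+\eps v\otimes v-ng,\qquad n-\eps|v|^2=q+\eps S,\\
\psi=-\eps\tau,\qquad \divg h+w=-\eps y .
\end{gather*}
By~\eqref{eq:L}, the integrand of $\lp L\bh,\bh\rp_m$ may be taken to be
\begin{equation}\label{eq:a}
I:=|\nabla h|^2-2\lp\Rm(h),h\rp+2\eps|w|^2+\eps|z|^2-4\eps\tau\lp H,h\rp+2\eps(n-\eps S)\tau^2 .
\end{equation}
Integrating $\nabla_ih_{jk}\nabla_jh_{ik}$ by parts and commuting derivatives gives
\begin{equation}\label{eq:b}
|\nabla h|^2\doteq\tfrac12|C|^2+\lp\Rm(h),h\rp+n|h|^2-\eps|w|^2+\eps^2|y|^2 .
\end{equation}
In dimension three,
\[
\lp\Rm(h),h\rp=-2\lp\Ric,h^2\rp+2\tau\lp\Ric,h\rp+\tfrac12R\bigl(|h|^2-\tau^2\bigr),
\]
and so
\begin{equation}\label{eq:c}
\begin{split}
-\lp\Rm(h),h\rp={}&2\lp H,h^2\rp-2\tau\lp H,h\rp+2\eps|w|^2-2\eps\lp y,w\rp\\
&-\tfrac12\bigl(S+\eps|v|^2+n\bigr)\bigl(|h|^2-\tau^2\bigr).
\end{split}
\end{equation}
The weighted divergence of $v$ is $S+|v|^2$. Hence
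\begin{gather}
C_{ijk}v_ih_{jk}\doteq\lp H,h^2\rp-\tfrac12(S+|v|^2)|h|^2-\eps\lp y,w\rp,\label{eq:d}\\
\lp z,y\rp\doteq-\tfrac12(S+|v|^2)\tau^2,\label{eq:e}\\
\lp z,w\rp\doteq\eps|y|^2-\tau\lp H,h\rp .\label{eq:f}
\end{gather}
The trace $D_{ijj}$ is $z+(1+\eps)y$. In dimension three this gives $|D|^2=|D^0|^2+|z+(1+\eps)y|^2$. Also
\[
\tfrac12|D|^2=\tfrac12|C|^2+2C_{ijk}v_ih_{jk}+|v|^2|h|^2-|w|^2 .
\]
Therefore~\eqref{eq:d} implies that
\begin{equation}\label{eq:g}
\tfrac12|C|^2+2\lp H,h^2\rp\doteq\tfrac12|D^0|^2+\tfrac12|z+(1+\eps)y|^2+S|h|^2+|w|^2+2\eps\lp y,w\rp .
\end{equation}
Substitute \eqref{eq:b}, \eqref{eq:c} and~\eqref{eq:g} into~\eqref{eq:a}, in this order, and remove $\lp z,y\rp$ using~\eqref{eq:e}. We obtain
\begin{align*}
I\doteq{}&\tfrac12|D^0|^2+\bigl(\tfrac12+\eps\bigr)|z|^2+(1+3\eps)|w|^2-(2+4\eps)\tau\lp H,h\rp+\tfrac12\bigl((1+\eps)S+q\bigr)|h|^2\\
&+\Bigl[\bigl(\eps+\tfrac32\eps^2\bigr)|v|^2+\bigl(\tfrac12+2\eps\bigr)(n-\eps S)\Bigr]\tau^2 .
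\end{align*}
Next write $|w|^2=\frac14|z+2w|^2-\frac14|z|^2-\lp z,w\rp$ and use~\eqref{eq:f}. This gives
\begin{align*}
I\doteq{}&\tfrac12|D^0|^2+\tfrac{1+3\eps}4|z+2w|^2+(1+\eps)\Bigl[\tfrac14|z|^2-\tau\lp H,h\rp+\tfrac12S|h|^2\Bigr]+\tfrac12q|h|^2\\
&+\Bigl[\tfrac12\eps(1+\eps)|v|^2+\bigl(\tfrac12+2\eps\bigr)q\Bigr]\tau^2 .
\end{align*}
Finally, $|z|^2\doteq S^2|\nabla(\tau/S)|^2-\tau^2S^{-1}\Delta_\phi S$, while~\eqref{eq:s} says that
\[
-S^{-1}\Delta_\phi S=2S^{-1}|H|^2+4\eps qS^{-1}|v|^2-2q-2\eps|v|^2 .
\]
Inserting these two formulas yields~\eqref{eq:identity}.
\end{proof}

\subsection{Invertibility}

Denote by $H^j_a$ the Sobolev space of $g$ with measure $e^{au}\dvol_g$ and pointwise norm $|h|^2+\psi^2$. This norm does not degenerate as $m\to0$.

\begin{Proposition}\label{prop:sobolev}
For each $A$ there is an $\eta\in(0,1)$ with the following property. If $\bg$ is $A$-controlled and $|a-m|\leq\eta$, then $L,P\colon H^{j+2}_a\to H^j_a$ are invertible, and their inverses are bounded in terms of $A$ and $j$.
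\end{Proposition}

\begin{proof}
Constants depend only on $A$ and $j$. Since $\Delta_\phi u=n-q$, every function $\omega$ satisfies
\begin{equation}\label{eq:hardy}
\int(n-q)\omega^2\,dv_\phi\leq2A\|\omega\|_{L^2}\|\nabla\omega\|_{L^2}.
\end{equation}

Suppose first that $m>0$. Let $\bh$ be as in Proposition~\ref{prop:identity}, and put $E:=\lp L\bh,\bh\rp_m$. The last term of~\eqref{eq:identity} bounds the integral of $|h|^2+\eps\tau^2$ over $\{q\geq1/(2A)\}$ by $CE$.

Let $\zeta$ be a cutoff function of $q$ which equals $1$ on $\{q\leq1/(2A)\}$ and $0$ on $\{q\geq1/A\}$. Its gradient is bounded. On its support, $1\leq s\leq n$ and $n-q\geq1$. Apply~\eqref{eq:hardy} to $\omega=\zeta\tau/s$ and use the third term of~\eqref{eq:identity}. This gives $\eps\int\tau^2dv_\phi\leq CE$. On $\{q\leq1/A\}$ we have $(1+\eps)S\geq1$, and $H/S=\nabla^2u/s$ is bounded. The fourth term of~\eqref{eq:identity} now controls $h$ there. Thus $\|\bh\|_m^2\leq CE$.

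The operator $L$ is self-adjoint and bounded below. By~\eqref{eq:P}, $\beta$ and $\tr$ intertwine $L$ with self-adjoint operators which are at least $n\geq2$. They therefore annihilate the spectral subspace of $L$ for $(-\infty,1]$. The previous estimate applies on that subspace, and so
\begin{equation}\label{eq:gap}
\lp L\bh,\bh\rp_m\geq c\|\bh\|_m^2\qquad\text{for all }\bh\in H^2_m,
\end{equation}
with $c=c(A)>0$. In particular, $L$ is invertible and $\|h\|_{L^2}\leq C\|L\bh\|_{H^0_m}$.

If $m=0$, then $g$ is hyperbolic. The first component of $L\bh$ is then $-\Delta h-2h+2(\tr h)g$. This operator is at least $1$, because $\int|\nabla h|^2\geq3\int|h|^2$ for trace-free $h$. So the same bound on $h$ holds.

In either case, the operator acting on $\psi$ in~\eqref{eq:L} is $-\Delta_\phi+2q+2m|\nabla u|^2$, which is uniformly coercive by~\eqref{eq:hardy}. Hence $L$ is invertible and $\|\bh\|_{H^0_m}\leq C\|L\bh\|_{H^0_m}$.

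Higher derivatives are estimated by integrating by parts and using Lemma~\ref{lem:bounded}; no lower bound on the injectivity radius is needed. Conjugating by $e^{(a-m)u/2}$ changes $L$ by a first-order operator of size $O(|a-m|)$, which gives the claim for $a$ near $m$. The same arguments apply to $P\geq n$.
\end{proof}

Inequality~\eqref{eq:gap} proves Theorem~\ref{thm:stable}.

\begin{Proposition}\label{prop:holder}
For every Poincar\'e structure and every $\delta\in(0,n)$, the map $L\colon C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ is an isomorphism.
\end{Proposition}

\begin{proof}
We use the following result of Mazzeo~\cite[Section~6]{Mazzeo}. Let $L_0$ be a second-order elliptic uniformly degenerate operator with coefficients smooth up to $M$. Suppose that its indicial roots are constant and avoid the strip $0<\operatorname{Re}\lambda<n$. Suppose also that its normal operator is invertible on $L^2(r^{-m}\dvol)$, whose critical weight $n/2$ lies in this strip. Then there is an operator $G$, bounded from $C^{0,\alpha}_\delta$ to $C^{2,\alpha}_\delta$ for every $\delta\in(0,n)$, such that $GL_0-1$ and $L_0G-1$ improve every weight in $(0,n)$ to every other.

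Let $L_0$ be the operator~\eqref{eq:L} formed from $\bg_0$. Its normal operator is~\eqref{eq:L} on the hyperbolic half-space with $u=-\log r$. This is a solution with $q=0$ and $s=2$, to which the proofs of Propositions~\ref{prop:identity} and~\ref{prop:sobolev} apply with $\zeta=1$. So the normal operator is invertible.

The indicial operator is $\lambda(n-\lambda)$ plus a constant matrix. This matrix acts by $0$ on trace-free tangential tensors, by $n+1$ on mixed components, and by $2n$ on the normal component. If $B$ is the coefficient of the tangential metric, it acts on $(B,\psi)$ by $\left(\begin{smallmatrix}4&2m\\4&2m\end{smallmatrix}\right)$, which has eigenvalues $0$ and $2n$. Hence no indicial root lies in the strip.

The coefficients of $L-L_0$ are $O(r^{\delta_0})$ for some $\delta_0>0$. By iteration, if $\bh\in C^{2,\alpha}_\delta$ and $L\bh\in C^{0,\alpha}_{\delta'}$ with $0<\delta<\delta'<n$, then $\bh\in C^{2,\alpha}_{\delta'}$. The kernel of $L$ thus lies in $H^2_m$ and is trivial.

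To solve $L\bh=\be$, set $a=m+\eta$. Applying $G$ repeatedly, we reduce to the case where $\be$ has weight greater than $1+a/2$. Proposition~\ref{prop:sobolev} then gives a solution in $H^2_a$. It lies in $C^{2,\alpha}_{a/2}$ by local elliptic estimates, and we improve its weight as above.
\end{proof}

\section{Formal and local theory}\label{sec:local}

\begin{Lemma}\label{lem:formal}
Fix a parameter $p_0=(m_0,\nu_0)$ and let $0<\delta<m_0+2$. For $p$ near $p_0$ there are structures $\tg_p$, depending smoothly on $p$, which near $M$ have the form
\[
\tg_p=\bigl(r^{-2}(dr^2+\gamma_r),\ 2\log(f_r/r)\bigr).
\]
Here $\gamma_r$ and $f_r$ are polynomials in $r^2$ with constant terms $\gamma$ and $1$. The error $\mE(\tg_p)$ and its $p$-derivatives lie in $C^j_\delta$ for every $j$. If $\delta>2$, then
\begin{equation}\label{eq:expansion}
f_r=1-\frac{Y_\phi^m}{2m}r^2+O(r^4),\qquad Y_\phi^m=\frac{n\nu-2K}{2(m+1)}.
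\end{equation}
\end{Lemma}

\begin{proof}
If $\delta\leq2$, take $\tg_p=\bg_0$. Otherwise choose $k$ with $2k<\delta\leq2k+2$, and carry out the first $k$ steps of the recursion in~\cite[Section~4]{CK}, with $\rho=-r^2/2$. Step $l$ requires only that $(2l-n)(l-n)\neq0$. The Bianchi identity then controls the remaining components, and the error is $O(r^{2k+2})$. The standing assumption $d\geq3$ of~\cite{CK} is not used in these steps, since $2k<n$. The parameter $\mu$ enters only through $\nu$. Equation~\eqref{eq:expansion} is the first step, computed in~\cite[Section~4.4]{CK}.
\end{proof}

\begin{Proposition}\label{prop:local}
Let $\bg\in\bg_0+C^6_{\delta_0}$ be a Poincar\'e structure with parameter $p$.
\begin{enumerate}[label=$(\roman*)$]
\item If $\delta$ and $\tg_p$ are as in Lemma~\ref{lem:formal}, then $\bg$ is equivalent to a structure in $\tg_p+\bigcap_jC^j_\delta$.
\item Two Poincar\'e structures with the same parameter are equivalent, provided that this parameter is sufficiently close to $p$ and both are sufficiently close to $\bg$ in $C^6_{\delta_0}$.
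\end{enumerate}
\end{Proposition}

\begin{proof}
Fix a small $\delta_1\in(0,\min(\delta_0,\delta,1))$. The maximum principle, with barrier $e^{-\delta_1u}$, shows that $P\colon C^{4,\alpha}_{\delta_1}\to C^{2,\alpha}_{\delta_1}$ is invertible. By cutting off and mollifying, we find smooth structures $\bg'=(g',2u')$ which equal $\tg_p$ near $M$, are uniformly bounded in $C^6$, and are arbitrarily close to $\bg$ in $C^{3,\alpha}_{\delta_1}$. For a structure $\bg_1$, define
\[
W(\bg_1):=g_1^{ij}(\Gamma_1-\Gamma')_{ij}-m\nabla^{g_1}u_1+me^{2(u'-u_1)}\nabla^{g'}u' .
\]
Then $W(\bg')=0$, and the linearization of $W$ at $\bg'$ is $\beta$.

The condition $W(\Phi_*\bg_1)=0$ is a semilinear elliptic equation for $\Phi=\exp^{g'}Y$, namely a weighted harmonic map equation. Up to sign, its linearization is close to $P$ when $\bg_1$ and $\bg'$ are close to $\bg$. By the inverse function theorem, it has a small solution $Y\in C^{4,\alpha}_{\delta_1}$. So every Poincar\'e structure near $\bg$ is equivalent to a solution of the quasilinear elliptic system
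\[
\mE(\bg_1)-\delta^*W(\bg_1)=0
\]
which is close to $\bg$ in $C^{2,\alpha}_{\delta_1}$.

The difference $\bk$ of two such solutions satisfies $L'\bk=0$, where the coefficients of $L'$ are $C^{0,\alpha}$-close to those of $L$. Proposition~\ref{prop:holder} gives $\bk=0$, which proves~$(ii)$.

Similarly, $\bk=\Phi_*\bg-\bg'$ satisfies an equation $L'\bk=-2\mE(\bg')\in C^{0,\alpha}_\delta$. If $\bg'$ is close enough to $\bg$, then $L'$ is invertible at both weights $\delta_1$ and $\delta$. Hence $\bk\in C^{2,\alpha}_\delta$, and Schauder estimates give~$(i)$.
\end{proof}

We now bound $\nabla u$ in terms of the boundary data alone.

\begin{Proposition}\label{prop:gradient}
A Poincar\'e structure with $m>0$ satisfies $|\nabla u|\leq1+\kappa e^{-2u}$, where
\[
\kappa:=\max\Bigl(0,\ \max_M\frac{n\nu-2K}{2m(m+1)}\Bigr).
\]
\end{Proposition}

\begin{proof}
Put $x:=|\nabla u|-1$. Since $m|\nabla u|^2<n$, we have $mx<1$. Define
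\[
Q:=e^{2u}x\,(1-mx/4)^{-(4+m)/m}.
\]
Then $Q\geq e^{2u}x$ where $x>0$. By Proposition~\ref{prop:local}, with $\delta>2$, and~\eqref{eq:expansion}, the boundary value of $Q$ is $Y_\phi^m/m$. It thus suffices to rule out a positive interior maximum of $Q$.

Near such a maximum, $|\nabla u|^2\leq B(u)$ with equality at the point, where $B$ is defined implicitly by holding $Q$ constant. Put $\ell:=x(4-mx)$. At the point,
\[
B'=-\ell,\qquad BB''=\ell(2-mx)(1+x).
\]
The first derivative test shows that $\nabla u$ is an eigenvector of $\nabla^2u$ with eigenvalue $-\ell/2$. Hence $2|\nabla^2u|^2\geq\frac12\ell^2+(s+\frac12\ell)^2$. The second derivative test and~\eqref{eq:bochner} then give
\[
0\geq\tfrac12\ell^2+\bigl(s+\tfrac12\ell\bigr)^2+2(q-s)(1+x)^2+\ell(n-q)-\ell(2-mx)(1+x).
\]
Since $s=2-mx(2+x)-q$, the right side equals
\[
q^2+2q\bigl(nx(2+x)-\ell\bigr)+3m^2x^2+(4m+5m^2)x^3+\bigl(2m+\tfrac74m^2\bigr)x^4 .
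\]
This is positive, because $\ell\leq4x$. We have reached a contradiction.
\end{proof}

Consider the set of parameters
\[
\mP:=\{(m,\nu):m>0,\ \nu<0\}\cup\{(0,\nu):\nu<\min(0,\min_MK)\}.
\]

\begin{Corollary}\label{cor:control}
For each compact subset of $\mP$ there is an $A$ such that every Poincar\'e structure with $m>0$ and parameter in this subset is $A$-controlled.
\end{Corollary}

\begin{proof}
We have $\kappa=0$ near each point of $\mP$ with $m=0$. So $\kappa$ is bounded on the compact set. Now use $e^{-2u}=q/|\nu|<n/|\nu|$ and $s\geq n-q-m(1+\kappa q/|\nu|)^2$.
\end{proof}

\section{Global theory}\label{sec:global}

\subsection{The case $m=0$}

\begin{Proposition}\label{prop:base}
If $X$ is hyperbolizable and $\nu<0$, then there is a Poincar\'e structure with parameter $(0,\nu)$, and it is unique up to equivalence.
\end{Proposition}

\begin{proof}
The equations say that $g$ is hyperbolic and that $\Delta u=2+\nu e^{-2u}$.

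By Thurston's hyperbolization theorem~\cite{Thurston,Kapovich} and quasiconformal deformation theory~\cite{AB,Marden}, $X^\circ$ has a convex cocompact hyperbolic metric $g$ with conformal boundary $(M,[\gamma])$. Putting $g$ in normal form relative to $\gamma$, we arrange that $g-g_0\in C^j_2$ for all $j$. Let $\omega>0$ solve $\Delta\omega=-r$ with $\omega=O(r)$. The function $2+\nu e^{-2u}$ is increasing in $u$, so $u_0\pm C\omega$ are a supersolution and a subsolution for large $C$. They yield a solution with $u-u_0\in C^j_1$ for all $j$.

Let $\bg_1$ and $\bg_2$ be two solutions. Both metrics are convex cocompact. The identity of $X^\circ$ lifts to an equivariant bi-Lipschitz map of $\mathbb H^3$, whose boundary extension is quasiconformal. Along any sequence of points leaving the compact subsets of $X^\circ$, this map subconverges, after recentering, to an isometry. The boundary extensions converge as well. So the extension is conformal almost everywhere on the domain of discontinuity. The limit set has measure zero~\cite{Ahlfors}, and hence the extension is a M\"obius transformation.

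This transformation induces an isometry $\Phi\colon(X^\circ,g_1)\to(X^\circ,g_2)$. The same limiting argument shows that the distance from $x$ to $\Phi(x)$ tends to zero at infinity. Thus $u_1-u_2\circ\Phi$ tends to zero at infinity, and it vanishes by the maximum principle.
\end{proof}

\subsection{Continuation in the parameters}

Let $p(t)$, $t\in[0,1]$, be a line segment in $\mP$ with $m>0$ except possibly at one endpoint. By Corollary~\ref{cor:control} and Proposition~\ref{prop:base}, all Poincar\'e structures with parameters on the segment are $A$-controlled for a single $A$. Let $\eta$ be given by Proposition~\ref{prop:sobolev}.

Divide $[0,1]$ into finitely many closed intervals $J$, on each of which there are constants $a>0$ and $\delta$ with
\[
|a-m(t)|\leq\eta,\qquad 1+a/2<\delta<n(t),
\]
and a family $\tg_t$ as in Lemma~\ref{lem:formal}. Fix one interval $J$. Let $\mH^j$ be the $H^j$-space of $g_0$ with measure $r^{-a}\dvol_{g_0}$. Then $C^j_\delta\subset\mH^j$ and $\mH^{10}\subset C^6_{a/2}$. By Proposition~\ref{prop:local}, every Poincar\'e structure with parameter $p(t)$ is equivalent to one in $\tg_t+\mH^{10}$.

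\begin{Proposition}\label{prop:continue}
Let $t_0$ be the left endpoint of $J$. Every Poincar\'e structure in $\tg_{t_0}+\mH^{10}$ with parameter $p(t_0)$ extends to a family $\bg_t=\tg_t+\bk_t$, $t\in J$, of Poincar\'e structures with parameters $p(t)$, such that $\bk_t$ is continuous in $\mH^{10}$.
\end{Proposition}

\begin{proof}
\emph{Step 1: an ordinary differential equation.}
Cover $X^\circ$ by $g_0$-balls $B_i$ of a small fixed radius and with bounded overlap. Take a subordinate partition of unity $\chi_i$ with uniformly bounded derivatives. Write $i\sim l$ if $B_i\cap B_l\neq\varnothing$, and let $r_i$ be the value of $r$ at the center of $B_i$. Fix $\theta>0$ so small that $\tg_t+\bk$ is uniformly equivalent to $\bg_0$ on $B_i$ whenever $\|\bk\|_{H^{10}(B_i)}\leq\theta$. Set
\[
d_i:=\min\bigl(1,\ \theta^{-1}\|\bk\|_{H^{10}(B_i)}\bigr),\qquad \chi:=\sum_i(1-d_i)\chi_i .
\]
Call $B_i$ \emph{good} if $d_i<1$, and \emph{bad} otherwise.

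Let $\dot\mE$ denote the derivative of~\eqref{eq:E} with respect to its parameters along $p(t)$. Consider the equation
\begin{equation}\label{eq:ode}
\partial_t\bg=\chi\,\partial_t\tg+\bw,\qquad \bw:=L^{-1}\be,\qquad \be:=-2\dot\mE(\bg)-2D\mE_\bg(\chi\,\partial_t\tg),
\end{equation}
where $L$ is formed from $\bg=\tg_t+\bk$. If $\bk=0$, then $\be=-2\frac d{dt}\mE(\tg_t)$, which lies in $C^8_\delta$. It follows that $\bk\mapsto\be$ is locally Lipschitz from $\mH^{10}$ to $\mH^8$. Likewise $\bk\mapsto(\chi-1)\partial_t\tg$ is locally Lipschitz on $\mH^{10}$. By Proposition~\ref{prop:sobolev}, $L$ is invertible near every Poincar\'e structure. There,~\eqref{eq:ode} is a locally Lipschitz equation for $\bk\in\mH^{10}$.

Along a solution, $\frac d{dt}\mE=\delta^*\beta\bw$. Differentiating $\beta\mE=0$ gives $P(\beta\bw)=2(\partial_t\beta)\mE$. Since $P$ is invertible near Poincar\'e structures, locally in time we have
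\[
\|\tfrac d{dt}\mE\|_{\mH^1}\leq C\|\mE\|_{\mH^1}.
\]
So the condition $\mE=0$ is preserved.

It remains to show that a solution on $[t_0,t_*)$, with $t_*\in J$, converges in $\mH^{10}$ to a structure as $t\to t_*$. The limit is then a Poincar\'e structure, from which the solution continues. All constants below are independent of $t<t_*$.

\emph{Step 2: control near infinity.}
Put $V_i(t):=\int_{B_i}e^{au}\dvol_g$, computed in $\bg_t$, and
\[
\mA(t):=\sum_id_i^2\bigl(V_i+r_i^{-a}\bigr).
\]
This function is finite and locally Lipschitz. On a good ball, $V_i$ is comparable to $r_i^{-a}$, and the Sobolev norms of $g$ and $g_0$ of order at most $10$ are uniformly equivalent. We claim that
\begin{equation}\label{eq:error}
\|\be\|_{H^8_a}^2\leq C(1+\mA).
\end{equation}

If every $B_i$ with $i\sim l$ is good, then
\[
\|\be\|_{H^8(B_l)}\leq C\Bigl(r_l^\delta+\sum_{i\sim l}d_i\Bigr).
\]
Since $\sum_lr_l^{2\delta-a}<\infty$, these balls $B_l$ contribute at most $C(1+\mA)$.

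Now suppose that $B_l$ meets a bad ball $B_i$. All covariant derivatives of $\dot\mE(\bg)$ are bounded, by Lemma~\ref{lem:bounded}. The other term of $\be$ is a sum of terms supported in good balls, each bounded in $H^8$. So $B_l$ contributes at most $C(V_l+r_l^{-a})$. If $B_l$ is bad, this is $C$ times its own term in $\mA$. If $B_l$ is good, it is at most $Cr_i^{-a}=Cd_i^2r_i^{-a}$. Summing over $l$ proves~\eqref{eq:error}.

Proposition~\ref{prop:sobolev} now gives $\|\bw\|_{H^{10}_a}^2\leq C(1+\mA)$. For almost every $t$, we have $d_i'=0$ on bad balls, while on good balls
\[
d_i'\leq C\|\bw\|_{H^{10}(B_i)}+C\sum_{l\sim i}d_l .
\]
On every ball,
\[
V_i'\leq CV_i+C\int_{B_i}|\bw|^2e^{au}\dvol_g .
\]
Therefore $\mA'\leq C(1+\mA)$. Gronwall's inequality yields
\begin{equation}\label{eq:bounds}
\mA\leq C,\qquad \|\bw\|_{H^{10}_a}\leq C .
\end{equation}

Since $a>0$, the bad balls stay inside a fixed compact domain $\Omega=\{r\geq r_0\}$. Enlarging $\Omega$, we may assume that $\bg_t$ is uniformly equivalent to $\bg_0$ near $\partial\Omega$ and outside $\Omega$. As $\Delta u>0$, the function $u$ is uniformly bounded above on $\Omega$. It is bounded below everywhere by Proposition~\ref{prop:negative}. Hence $g\leq Cg^*$ on $X^\circ$, and $g^*\leq Cg$ near $\Omega$.

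\emph{Step 3: absence of collapse.}
Let $b_t(x)$ be the volume of the unit ball about $x$ in $g_t$. Suppose that $b_t(x)\geq b>0$. The Bishop--Gromov inequality, the Sobolev embedding and~\eqref{eq:bounds} show that $|\partial_t\bg|\leq C(b)$ on the ball of radius $2$ about $x$. Consequently
\begin{equation}\label{eq:thick}
|\partial_tb_t(x)|\leq C(b)\qquad\text{whenever }b_t(x)\geq b .
\end{equation}

The curvature of $g_t^*$ lies in $[-C,0)$, and its injectivity radius is uniformly bounded below outside $\Omega$. Choose $\iota>0$ much smaller than both this bound and the Margulis constant. There is a $b>0$ such that $b_t(x)\geq b$ wherever $g_t^*$ has injectivity radius at least $\iota$. Fix $t_1$ so close to $t_*$ that, by~\eqref{eq:thick}, $b_{t_1}(x)\geq b$ implies $b_t(x)\geq b/2$ for all $t\in[t_1,t_*)$.

The $\iota$-thin part of $g^*_{t_1}$ is relatively compact. By the thick--thin decomposition~\cite[\S10]{BGS}, it lies in the interiors of finitely many disjoint smooth solid tori $\Theta\cong D^2\times S^1$. Outside these interiors we have $b_t\geq b/2$, and so $|\partial_t\bg|\leq C$, for $t\in[t_1,t_*)$. In particular, the meridians $\partial D^2\times\{\sigma\}$ of each $\Theta$ have $g_t^*$-length at most a constant $\Lambda$.

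Fix such a $t$. Each meridian is null-homotopic, so it lifts to a closed curve in the universal cover. That cover is a Cartan--Hadamard manifold for $g_t^*$. Cone off each lifted meridian by geodesics from its initial point. The cones depend continuously on $\sigma$, and they define a map $D^2\times S^1\to X^\circ$ which agrees with the inclusion of $\Theta$ on the boundary. Its image lies within distance $\Lambda$ of $\partial\Theta$.

The difference between this map and the inclusion is a three-cycle. Since $H_3(X^\circ)=0$, its local degree vanishes everywhere, and so the image of the map contains $\Theta$. Thus every point of $\Theta$ is within $g_t$-distance $C\Lambda$ of a point where $b_t\geq b/2$. By the Bishop--Gromov inequality, $b_t\geq c>0$ on all of $X^\circ$.

\emph{Step 4: convergence.}
By Step~3 and~\eqref{eq:bounds}, $\partial_t\bg$ is bounded in the $C^8$-norm of $g_t$. So the metrics $g_t$ are uniformly equivalent to $g_0$. By induction on the order of the derivative, $\bg_t$ is bounded in the $C^8$-norm of $g_0$ on $\Omega$.

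Now convert the $H^{10}$-bound in~\eqref{eq:bounds} from $g_t$ to $g_0$. The derivatives of $g_t$ of orders $9$ and $10$ appear linearly, with bounded coefficients. Together with the estimates on good balls, this gives
\[
\|\partial_t\bk\|_{\mH^{10}}\leq C\bigl(1+\|\bk\|_{\mH^{10}}\bigr).
\]
Hence $\bk_t$ converges in $\mH^{10}$, and the limiting metric is positive definite.
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:negative} proves~$(iii)$ and the necessity in~$(i)$. Suppose then that $X$ is hyperbolizable. Choose $\nu_0<\min(\nu,\min_MK)$. Join $(m,\nu)$ to $(m,\nu_0)$, and then to $(0,\nu_0)$, by line segments. These lie in $\mP$.

Proposition~\ref{prop:base} gives a Poincar\'e structure at $(0,\nu_0)$. Follow the path backward, applying Propositions~\ref{prop:local}$(i)$ and~\ref{prop:continue} on each of the finitely many intervals $J$. We arrive at a Poincar\'e structure with parameter $(m,\nu)$. This proves~$(i)$.

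For~$(ii)$, continue two Poincar\'e structures from $(m,\nu)$ to $(0,\nu_0)$ in the same way. On each interval $J$ we obtain two continuous families $\bg_t$ and $\bg_t'$. The set of $t\in J$ at which they are equivalent is closed, by Lemma~\ref{lem:closed}.

It is also open. Suppose that $\Phi^*\bg'_{t_1}=\bg_{t_1}$. Then $\Phi$ is an isometry with bounded displacement, so $\Phi^*\bg_t'$ is continuous in $\bg_0+C^6_{\delta_0}$ for some $\delta_0>0$. Proposition~\ref{prop:local}$(ii)$ now applies for $t$ near $t_1$.

The two structures at $(0,\nu_0)$ are equivalent by Proposition~\ref{prop:base}. Hence so are the original two.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:high}]
Put $m=0$ in case~$(i)$. Apply Theorem~\ref{thm:main} with dimensional parameter $m+k$ and curvature parameter $\nu/(m+k-1)$, and let $(g_+,f_+)$ be the solution. By the warped product formulas, $(g_++f_+^2g_N,f_+)$ solves~\eqref{eq:main} with $d=k+2$. When $m=0$, the first equation says that the metric is Einstein. By Proposition~\ref{prop:local}$(i)$, with $\delta>3$, the compactification may be taken to be of class $C^2$. It has the required boundary values.
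\end{proof}

\section{The sign of the curvature parameter}\label{sec:sharp}

If $\Sigma$ is a closed orientable surface of genus at least two, then $\Sigma\times[0,1]$ is hyperbolizable. The next result therefore shows that Theorem~\ref{thm:main}$(i)$ fails for $m\geq1$ and $(m-1)\mu\geq0$. For $m=1$ it is a form of topological censorship~\cite{GSWW}.

\begin{Proposition}\label{prop:sharp}
If $X$ carries a Poincar\'e structure with $m\geq1$ and $\nu\geq0$, then $M$ is connected.
\end{Proposition}

\begin{proof}
Suppose not. Using $r^2$ as a barrier near $M$, solve $\Delta_\phi\omega=0$ with boundary value $1$ on one component of $M$ and $0$ on the others. Then $|\nabla\omega|=O(r^2)$. So $Z:=e^{2u}|\nabla\omega|^2$ tends to zero at infinity and attains a positive maximum.

Where $Z>0$, put $e:=\nabla\omega/|\nabla\omega|$ and compute modulo multiples of $\nabla\log Z$. We have $\nabla^2\omega(e,\cdot)=-|\nabla\omega|\,du$ and $\Delta\omega=-m(eu)|\nabla\omega|$. Hence
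\[
\frac{|\nabla^2\omega|^2}{|\nabla\omega|^2}\geq2|\nabla u|^2-(eu)^2+\frac12(m-1)^2(eu)^2 .
\]
The weighted Bochner formula then gives
\[
\Delta_\phi\log Z\geq-2q+(m^2-1)(eu)^2\geq0,
\]
since now $q\leq0$. By the strong maximum principle, $Z$ is constant. This is a contradiction.
\end{proof}

\end{document}
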